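\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbM}{\mathbb{M}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbY}{\mathbb{Y}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rp}{\mathrm{p}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\rqq}{\mathrm{q}}
\newcommand{\ol}{\overline}
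\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\bdim}{\mathbf{dim}}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Orbit closures for Euclidean and Dynkin quivers]
{Normality of orbit closures \\ for Euclidean and Dynkin quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all representations $M$ of a Euclidean quiver whose
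orbit closure is normal. This happens if and only if the orbit
closure is Cohen--Macaulay, and if and only if $M$ has, up to
isomorphism, only finitely many subrepresentations or only finitely
many quotients. In particular, it happens for every regular
representation. The same method shows that all orbit closures for
Dynkin quivers, including those of type $\mathbb{E}$, are normal and
Cohen--Macaulay. In characteristic zero all these normal varieties
have rational singularities.
\end{abstract}

\maketitle

\section*{Introduction and the main results}

We work over an algebraically closed field $k$ of arbitrary
characteristic. Algebras, and modules over them, are finite
dimensional. We write $[i, j]$ for the set of integers $l$ with $i
\leq l \leq j$.

The modules of a given dimension over an algebra $A$ are the points
of an affine scheme, and their isomorphism classes are the orbits of
a general linear group acting on it. Let $\calO (M)$ be the orbit of
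a module $M$ and $\ol{\calO (M)}$ its closure. A basic problem about
these varieties is to decide when they are normal or
Cohen--Macaulay; see the survey~\cite{ZwaraSurvey}.

For Dynkin quivers of types $\mathbb{A}$ and $\mathbb{D}$ both
properties always hold~\cite{ADK, BZ1, BZ2}. In type $\mathbb{E}$ the
question has remained open. There the orbit closures are known to be
unibranch~\cite{ZwaraUni} and regular in codimension
two~\cite{ZwaraDynkin}. In characteristic zero, those of the so-called
$1$-step representations have rational singularities, by the work of
Sutar~\cite{Sutar} and of L\H{o}rincz and Weyman~\cite{LW}.

For Euclidean quivers the answer depends on the module.
Zwara~\cite{ZwaraBad} found a Kronecker module whose orbit closure
has neither property, and Chindris~\cite{Chindris} carried this
example over to the other Euclidean quivers. In the positive
direction, Bobi\'nski~\cite{Bobinski} proved that the closures of the
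\emph{maximal} orbits are normal complete intersections. The
singularities along orbits of codimension two are classified
in~\cite{ZwaraEuclid}, and the normalizations of certain $1$-step
orbit closures are studied in~\cite{Sutar, LW}.

Our main result settles the problem for every module over a Euclidean
quiver.

\begin{maintheorem} \label{thm Euclid}
Let $\Delta$ be a Euclidean quiver without oriented cycles and $M$ a
$k \Delta$-module. The following conditions are equivalent.
\begin{enumerate}
\item $\ol{\calO (M)}$ is normal.
\item $\ol{\calO (M)}$ is Cohen--Macaulay.
\item Up to isomorphism, $M$ has only finitely many submodules or
only finitely many factor modules.
\end{enumerate}
If they hold and $k$ has characteristic zero, then $\ol{\calO (M)}$
has rational singularities.
\end{maintheorem}

Condition~(3) fails exactly when the general simple homogeneous
module is both a submodule and a factor module of $M$
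(Lemma~\ref{lemma criterion}). We single out two consequences.

\begin{maincorollary} \label{cor Euclid}
Let $\Delta$ and $M$ be as above.
\begin{enumerate}
\item If $M$ has no nonzero preprojective direct summand, or no
nonzero preinjective one, then $\ol{\calO (M)}$ is normal and
Cohen--Macaulay. This applies to all regular modules.
\item If $\Delta$ is the Kronecker quiver, then $\ol{\calO (M)}$
fails to be normal if and only if $M$ has non-simple indecomposable
direct summands of both kinds, preprojective and preinjective.
\end{enumerate}
\end{maincorollary}

A module with a maximal orbit is regular or has no self-extensions
(see the introduction of~\cite{Bobinski}), so we recover the
normality and the Cohen--Macaulay property proved there. The complete
intersection property does not extend to our setting. Already for the
Kronecker quiver, the variety of $4 \times 2$ matrices of rank at
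most $1$ is an orbit closure.

Part of the argument is valid for arbitrary algebras, and it answers
the question for type $\mathbb{E}$. A \emph{cycle} is a sequence $X_0
\to X_1 \to \cdots \to X_t = X_0$, $t \geq 1$, of nonzero
non-isomorphisms between indecomposable modules.

\begin{maintheorem} \label{thm Dynkin}
Let $M$ be a module over any algebra. Assume that, up to isomorphism,
only finitely many indecomposable modules embed into powers of $M$,
and that they form no cycle. Then $\ol{\calO (M)}$ is normal and
Cohen--Macaulay, and it has rational singularities in characteristic
zero. In particular, this is true for every representation of every
Dynkin quiver.
\end{maintheorem}

The hypothesis also holds for all modules over
representation-directed algebras, and for all direct sums of modules
from a preprojective component. We do not know whether the absence of
cycles is needed.

Let us describe the strategy. We replace $\ol{\calO (M)}$ by the
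variety of submodules of a large injective module $I$ that are limits
of copies of $M$. It is resolved by a variety of subfunctors of $\Hom
(-, I)$. Desingularizations of this kind go back to
Zwara~\cite{ZwaraUni}; see also~\cite{CBS, PS}. The main point is a
vanishing theorem for polynomial functors of the tautological
\emph{quotient} bundles on this resolution. To prove it, we present
the resolution as a quotient of the stable part of a scheme of framed
modules, and we show that the unstable part does not contribute to
the equivariant cohomology of the Koszul complex.

The use of an auxiliary scheme of representations with relations is
modelled on Kraft and Procesi~\cite{KP}, although we do not need that
scheme to be a complete intersection. The treatment of Koszul
complexes in positive characteristic follows Donkin~\cite{Donkin}.
The weight estimate along the unstable strata is the one from the
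quantization theorem of Teleman~\cite{Teleman} and
Halpern-Leistner~\cite{HL}, and we prove the version that we need.
For a Euclidean quiver we apply the vanishing theorem to finitely
many regular and preinjective modules, and then add the preprojective
summands of $M$ by means of reflection functors.

The paper is organized as follows. Sections~\ref{sec quivers}
and~\ref{sec varieties} fix the notation for representations and
their varieties. Sections~\ref{sec good} and~\ref{sec framed} provide
the cohomological tools, and Section~\ref{sec subfunctors} contains
the vanishing theorem. Section~\ref{sec reflections} deals with
reflections. Sections~\ref{sec finite} and~\ref{sec infinite} treat
the two alternatives of Theorem~\ref{thm Euclid}, and
Section~\ref{sec proofs} concludes the proofs.

\section{Quivers and their representations} \label{sec quivers}

By~\cite{BongartzMorita} it suffices to consider basic algebras, so
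modules are representations of a bound quiver. A quiver $\Delta$ has
vertices $\Delta_0$ and arrows $\alpha : s \alpha \to t \alpha$. For
a vertex $x$ we have the simple module $S_x$, its dimension vector
$\be_x$, and its projective cover $P_x$. We put $\hom (M, N) :=
\dim_k \Hom (M, N)$. The facts recalled below can be found
in~\cite{ASS, BGP, Ringel}.

Let $\Delta$ have no oriented cycles. Its Euler form
\[
\langle a, b \rangle := \sum_{x \in \Delta_0} a_x b_x - \sum_{\alpha}
a_{s \alpha} b_{t \alpha}
\]
satisfies $\langle \bdim M, \bdim N \rangle = \hom (M, N) - \dim_k
\Ext^1 (M, N)$. If $x$ is a sink, the reflection functor $\sigma$
reverses the arrows at $x$ and replaces $N (x)$ by the kernel of
$\bigoplus_{t \alpha = x} N (s \alpha) \to N (x)$. It is left exact
and annihilates $S_x$. On the modules without the summand $S_x$ it is
fully faithful and preserves the Euler form.

For the rest of this section $\Delta$ is Euclidean. Each module has a
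decomposition $N = N_\rp \oplus N_\rr \oplus N_\rqq$ into a
preprojective, a regular and a preinjective part. There are no
nonzero maps from a later to an earlier one of these three classes,
and $\Ext^1$ from an earlier to a later class vanishes. Thus $N_\rqq$
and $N_\rr \oplus N_\rqq$ are functorial submodules of $N$.

The regular modules form an exact abelian subcategory, which is a
direct sum of uniserial categories, the tubes. The \emph{rank} of a
tube is the number of its simple objects, and their dimension vectors
add up to the minimal positive radical vector $\bh$. Almost all tubes
are homogeneous, i.e.\ of rank one. Lengths and composition factors
of regular modules are always taken in this abelian category. Outside
the homogeneous tubes there are only finitely many indecomposables of
each dimension. The indecomposable preinjective modules form no
cycle, and each has finitely many successors. The defect $\partial N
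:= \langle \bh, \bdim N \rangle$ is negative, zero and positive on
the indecomposable preprojective, regular and preinjective modules,
respectively.

Let $\Phi$ be the Coxeter functor, the composition of the reflections
at all vertices in a suitable order. For $t \geq 0$ there are
preprojective modules $P^t_x$ with $(\Phi^t N) (x) = \Hom (P^t_x,
N)$. A given preprojective module is annihilated by $\Phi^t$ for $t
\gg 0$. On the modules $N$ with $N_\rp = 0$ the functor $\Phi^t$ is
fully faithful and preserves the Euler form. Reflections send
preinjective modules to preinjective modules.

\begin{lemma} \label{lemma defect}
If $L \subseteq N$ is a submodule and $\partial L \geq \partial
N_\rqq$, then $\partial L = \partial N_\rqq$, $N_\rqq \subseteq L$,
and $L / N_\rqq$ is regular.
\end{lemma}

\begin{proof}
The module $L' := N_\rqq / (L \cap N_\rqq)$ is preinjective, while
$L'' := L / (L \cap N_\rqq)$ has no preinjective summand. Since
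$\partial L = \partial N_\rqq - \partial L' + \partial L''$, we get
that $L' = 0$ and that $L''$ is regular.
\end{proof}

\section{Varieties of representations} \label{sec varieties}

Let $\rep (\bd)$ be the scheme of modules with dimension vector
$\bd$, with its action of $\GL (\bd)$. An exact sequence $0 \to N'
\to M \to N'' \to 0$ gives $N' \oplus N'' \in \ol{\calO (M)}$, and an
exact sequence $0 \to U \to U \oplus M \to N \to 0$ gives $N \in
\ol{\calO (M)}$~\cite{Riedtmann}.

Varieties are reduced and irreducible. We call a variety \emph{mild}
if it is normal and Cohen--Macaulay and, in characteristic zero, has
rational singularities. This local property ascends and descends
along smooth morphisms.

For a module $I$, let $\Gr (I, \bd)$ be the projective scheme of its
submodules $N$ with dimension vector $\bd$. It carries the family
$\calQ$ of vector bundles $\calQ_x$ with fibres $I (x) / N (x)$. If
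$M \subseteq I$ and $\bd = \bdim M$, then $\Sigma (M, I) \subseteq
\Gr (I, \bd)$ denotes the closure of the set of submodules isomorphic
to $M$, with the reduced structure.

\begin{lemma} \label{lemma transfer}
Let $M \subseteq I$. Assume that $I$ is injective, or that the
algebra is hereditary and $\Ext^1 (I, I) = 0$. Let $\calH$ be the
scheme of pairs $(N, \iota)$, where $N \in \ol{\calO (M)}$ and $\iota
: N \to I$ is a monomorphism. Then $\calH$ is a variety, it is smooth
over $\ol{\calO (M)}$ of relative dimension $\hom (M, I)$, and it is
a principal $\GL (\bd)$-bundle over $\Sigma (M, I)$. In particular,
if all modules with dimension vector $\bd$ embed into $I$ and $\Sigma
(M, I)$ is mild, then $\ol{\calO (M)}$ is mild.
\end{lemma}

\begin{proof}
In both cases $\Ext^1 (N, I) = 0$ for all $N \subseteq I$. The
modules $N \in \ol{\calO (M)}$ with $\Ext^1 (N, I) = 0$ form an open
set on which $\hom (N, I)$ is constant, and $\calH$ is open in a
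vector bundle over this set. The scheme of all pairs $(N, \iota)$
with $N \in \rep (\bd)$ is a principal bundle over $\Gr (I, \bd)$. It
contains $\calH$ as a closed invariant subvariety, in which the pairs
with $N \simeq M$ are dense.
\end{proof}

For a Euclidean quiver the regular modules, and also the preinjective
ones, form open subsets of $\rep (\bd)$. Indeed, they are described
by the defects of their submodules and factor modules, and having a
submodule with a given dimension vector is a closed condition.

\begin{lemma} \label{lemma criterion}
Let $M$ be a module over a Euclidean quiver.
\begin{enumerate}
\item $M$ has infinitely many pairwise non-isomorphic submodules if
and only if the open set of the regular modules in $\rep (\bh)$ that
embed into $M_\rqq$ is nonempty. In this case almost all simple
homogeneous modules embed into $M_\rqq$.
\item Assume that $M$ has only finitely many submodules up to
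isomorphism. If $K$ is a regular submodule of a preinjective module
$N \in \ol{\calO (M_\rqq)}$, then each tube contains a simple object
that is not a composition factor of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs $(K, N)$ with $K \in \rep (\bh)$ regular and $N
\in \ol{\calO (M_\rqq)}$ preinjective. They form a variety on which
$\hom (K, N)$ is constant, so the pairs admitting an embedding form
an open subset. Hence, if there is such a pair, then the regular
modules embedding into $M_\rqq$ form a nonempty open subset of $\rep
(\bh)$. The orbits of the simple homogeneous modules have codimension
one, so almost all of them lie in this subset. Conversely, if $M$ has
infinitely many non-isomorphic submodules, then their summands meet
infinitely many tubes. Thus $M$ has a simple homogeneous submodule
$R$ with $\Hom (R, M_\rr) = 0$, and $R \subseteq M_\rqq$. This
proves~(1).

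For~(2) it remains to see that $K$ has a regular submodule with
dimension vector $\bh$ if all simple objects of some tube occur in
$K$. These objects are arranged in a cycle of length $r$, and the
composition factors of an indecomposable module form an arc starting
at its socle. If a summand of $K$ in this tube has length at least
$r$, take its submodule of length $r$. Otherwise choose a minimal set
of summands whose arcs cover the cycle, and pass to their submodules
whose arcs end just before the next arc begins.
\end{proof}

\section{Good filtrations} \label{sec good}

Let $G$ be a product of general linear groups. A rational $G$-module
is \emph{good} if it has a filtration by dual Weyl modules. We use
the following standard facts~\cite{ABW, Jantzen, Mathieu}. Good
modules have no higher cohomology. They are closed under tensor
products and under restriction to Levi subgroups. The $G$-invariants
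of a good $G \times G'$-module form a good $G'$-module. Characters
are good, and so are the symmetric powers of $V \otimes V'$ and $V
\otimes V'^*$ for the group $\GL (V) \times \GL (V')$. Thus the
coordinate rings of the representation spaces of quivers are good.

A strict polynomial functor $T$ of several vector spaces is
\emph{good} if it has a finite filtration by functors $S_{\lambda_1}
V_1 \otimes \cdots \otimes S_{\lambda_n} V_n$, where $S_\lambda$ is
the Schur functor. Good functors are closed under tensor products and
under substituting direct sums of variables for the variables. In
characteristic zero all modules and all polynomial functors are good.

\begin{lemma} \label{lemma covariants}
For a good functor $T$ and vector spaces $E$ and $V$, the natural map
\[
T (E, -) \to (k [\Hom (E, V)] \otimes T (V, -))^{\GL (V)}
\]
is surjective. Its kernel is good for the product of $\GL (E)$ and
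the general linear groups of the remaining variables.
\end{lemma}

\begin{proof}
Taking invariants is exact on good modules, so we may assume $T =
S_\lambda$. By the Cauchy filtration of $\Sym (E \otimes V^*)$, the
map is bijective if $\lambda$ has at most $\dim V$ rows. Otherwise
its target is zero.
\end{proof}

The next observation is due to Donkin~\cite{Donkin}.

\begin{lemma} \label{lemma Donkin}
Let $\bH^*$ be a cohomological functor on $G$-modules and $E$ a
$G$-module. Assume that $\bH^{> 0}$ vanishes on a class of modules
that is closed under tensoring with the symmetric powers of $E$. Then
$\bH^i (\Lambda^l E \otimes W) = 0$ for all $W$ in this class and $i
\geq \max \{ l, 1 \}$.
\end{lemma}

\begin{proof}
Use induction on $l$ and the exact sequence
\[
0 \to \Lambda^l E \to \Lambda^{l - 1} E \otimes E \to \cdots \to E
\otimes \Sym^{l - 1} E \to \Sym^l E \to 0. \qedhere
\]
\end{proof}

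Let $\calE$ be a finite family of vector bundles on a projective
variety $Z$. We call a coherent sheaf $\calF$ \emph{$\calE$-acyclic}
if $H^{> 0} (Z, \calF \otimes T (\calE)) = 0$ for each good functor
$T$. The same vanishing then holds for the bundle associated with any
finite dimensional good polynomial module.

Let $Z$ be Cohen--Macaulay with dualizing sheaf $\omega_Z$, let $\pi
: Z \to \Gr (I, \bd)$ be a morphism, and let $\calD$ be a line bundle
on $\Gr (I, \bd)$. We omit pull-backs from the notation and consider
two conditions.
\begin{enumerate}
\item[(V1)] $\calO_Z$ is $\calQ$-acyclic, and the map $T (I) \to H^0
(Z, T (\calQ))$ is surjective for each good functor $T$.
\item[(V2)] $\omega_Z \otimes \calD$ is $\calQ$-acyclic.
\end{enumerate}
Here $T (I)$ is the value of $T$ on the spaces $I (x)$.

\begin{proposition} \label{prop descent}
If $Z$ is mild, satisfies \textup{(V1)} and \textup{(V2)}, and $\pi$
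is birational onto its image $\Sigma$, then $\Sigma$ is mild and
satisfies \textup{(V1)} and \textup{(V2)}.
\end{proposition}

\begin{proof}
The bundle $\calL := \bigotimes_x \det \calQ_x$ is ample on $\Sigma$,
and its positive powers have the form $T (\calQ)$. For $l \gg 0$ we
have $H^0 (\Sigma, R^i \pi_* \calO_Z \otimes \calL^l) = H^i (Z,
\calL^l)$. So (V1) gives $R^{> 0} \pi_* \calO_Z = 0$ and the
surjectivity of $\calO_\Sigma \to \pi_* \calO_Z$. Hence $\Sigma$ is
normal, with rational singularities in characteristic zero. In the
same way (V2) gives $R^{> 0} \pi_* \omega_Z = 0$. By Grothendieck
duality, $R \pi_* \omega_Z$ is a shift of the dualizing complex of
$\Sigma$. Thus $\Sigma$ is Cohen--Macaulay and $\omega_\Sigma = \pi_*
\omega_Z$. Both conditions descend by the projection formula.
\end{proof}

\section{Framed representations} \label{sec framed}

Let $\Theta$ be a quiver with vertices $[1, n]$, possibly with
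oriented cycles, and let $u, v \in \bbN^n$. Put $V_i := k^{v_i}$, $G
:= \prod_i \GL (V_i)$ and
\[
\bbY := \bigoplus_\alpha \Hom (V_{s \alpha}, V_{t \alpha}) \oplus
\bigoplus_i V_i^{u_i}.
\]
A point of $\bbY$ is a representation $V$ with some marked vectors.
Let $V^0$ be the subrepresentation that they generate, and
$\bbY^\circ$ the open set where $V^0 = V$.

For a point outside $\bbY^\circ$, let $j$ be minimal with $V^0_j \neq
V_j$, and let $V'$ be the largest subrepresentation with $V'_j =
V^0_j$. Then $V^0 \subseteq V'$. The quotient $V / V'$ vanishes at
the vertices $i < j$, and it has no nonzero subrepresentation
vanishing at $j$. Let $\bbS_w$ be the set of points with $\bdim V /
V' = w$. Note that $w$ determines $j$.

Given $w$, fix decompositions $V_i = V_i' \oplus V_i''$ with $\dim
V_i'' = w_i$. Let $\lambda_w$ be the one-parameter subgroup of $G$
with weight $0$ on $V'$ and weight $1$ on $V''$. Put
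\[
\eta (w) := u \cdot w + \sum_\alpha (v - w)_{s \alpha} w_{t \alpha} -
(v - w) \cdot w,
\]
where the dot is the standard scalar product. We write $H_G^*$ for
the cohomology of equivariant quasi-coherent sheaves, i.e.\ for
cohomology on the quotient stack. For a function $g$, the subscript
$g$ indicates the open set where $g \neq 0$.

\begin{proposition} \label{prop window}
Let $g \in k [\bbY]^G$. Let $\calK$ be a bounded equivariant complex
on $\bbY_g$ with terms $\calO \otimes W^l$, where the $W^l$ are
finite dimensional $G$-modules. Assume that all $\lambda_w$-weights
of all $W^l$ are greater than $-\eta (w)$ whenever $\bbS_w$ meets the
support of the cohomology of $\calK$. Then the restriction $H_G^*
(\bbY_g, \calK) \to H_G^* (\bbY^\circ_g, \calK)$ is bijective.
\end{proposition}

\begin{proof}
The numbers $\dim V_i^0$ are lower semicontinuous. Where $j$ and
$\dim V^0_j$ are constant, each $V'_i$ is the kernel of a map of
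vector bundles, so each $w_i$ is lower semicontinuous. Order the
vectors $w$ by increasing $j$, then by decreasing $w_j$, and then by
increasing $\sum_i w_i$. Then each $\bbS_w$ is closed in the open
complement of the earlier ones. We remove these sets one at a time.
It suffices to show that the equivariant cohomology of $\calK$ with
supports in $\bbS := \bbS_w \cap \bbY_g$ vanishes. This is clear if
$\calK$ is exact along $\bbS$. Otherwise we prove it for each term
$\calO \otimes W$.

Put $\lambda := \lambda_w$ and let $P \subseteq G$ be the stabilizer
of $V'$. Let $\bbY_P \subseteq \bbY$ be the subspace where $V'$ is a
subrepresentation containing the marked vectors; it is the sum of the
weight spaces of $\lambda$ with weights at most $0$. On the reduced
scheme $\bbS$ the canonical subrepresentations form subbundles. Hence
$\bbS = G \times^P \bbS_P$ for a reduced subscheme $\bbS_P$ of
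$\bbY_P$. It is defined by the following open conditions: $g \neq 0$;
the subrepresentations $V^0$ and $V'$ agree at the vertices $1$,
\ldots, $j$; and $V / V'$ has no nonzero subrepresentation vanishing
at $j$. They depend only on the diagonal blocks. So $\bbS$ is smooth,
and $\bbS_P$ is the preimage of an open subset of the fixed space
$\bbY^\lambda$ under the projection $\bbY_P \to \bbY^\lambda$.

The local cohomology sheaf of $\calO \otimes W$ along $\bbS$ lies in
a single degree. It has an exhaustive increasing filtration with
factors
\[
\calF_m := W \otimes \det \calN \otimes (\Sym^m \calN^*)^*, \qquad m
\geq 0,
\]
where $\calN$ is the normal bundle. Moreover, $H_G^* (\bbS, \calF_m)
= H_P^* (\bbS_P, \calF_m)$. On $\bbS_P$ the bundle $\calN$ is the
cokernel of an embedding of trivial bundles with fibres
$\operatorname{Lie} G / \operatorname{Lie} P$ and $\bbY / \bbY_P$.
Both fibres have pure weight $1$, so $\det \calN$ is given by a
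character of weight $\eta (w)$. The functions on $\bbY_P$ have
non-negative weights. A \v{C}ech complex pulled back from
$\bbY^\lambda$ now shows that all weights of $H^* (\bbS_P, \calF_m)$
are positive.

The functions on the unipotent radical of $P$ have non-negative
weights under conjugation. So its cohomology with coefficients in
$H^* (\bbS_P, \calF_m)$ has positive weights too. As $\lambda$ is
central in a Levi subgroup of $P$, we get $H_P^* (\bbS_P, \calF_m) =
0$.
\end{proof}

The case of a single vertex gives a statement about Grassmann
bundles.

\begin{proposition} \label{prop Grassmann}
Let $B$ be a projective Cohen--Macaulay variety with a family $\calE$
of vector bundles, and $\calF$ an $\calE$-acyclic maximal
Cohen--Macaulay sheaf. Let $E' \to E''$ be a map between direct sums
of members of $\calE$, with $\rk E'' - \rk E' = v + a$ for some $v, a
\geq 0$. In the Grassmann bundle of rank $v$ quotients $\calU$ of
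$E''$, let $Z$ be the zero scheme of $E' \to \calU$. Assume that $Z$
is a variety of dimension $\dim B + v a$. Then the sheaves $\calF$
and $\calF \otimes (\det \calU)^{-a}$ on $Z$ are $(\calE,
\calU)$-acyclic, and the map
\[
H^0 (B, \calF \otimes T (\calE, E'')) \to H^0 (Z, \calF \otimes T
(\calE, \calU))
\]
is surjective for each good functor $T$.
\end{proposition}

\begin{proof}
Put $V := k^v$ and let $\bbY_B$ be the total space of $\Hom (E'',
V)$. The Grassmann bundle is $\bbY_B^\circ / \GL (V)$. For a module
$W$ over the product of $\GL (V)$ and the structure groups of
$\calE$, put $\bH^* (W) := H^*_{\GL (V)} (\bbY_B, \calF \otimes W)$.
If $W$ is good and polynomial in the variables $\calE$, then so is
$(\Sym (E'' \otimes V^*) \otimes W)^{\GL (V)}$, hence $\bH^{> 0} (W)
= 0$. For $c \in \{ 0, a \}$ put
\[
W_l := \Lambda^l (E' \otimes V^*) \otimes T (\calE, V) \otimes (\det
V)^{-c}.
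\]
Lemma~\ref{lemma Donkin} gives $\bH^i (W_l) = 0$ for $i \geq \max \{
l, 1 \}$.

Here $\eta (w) = w (\rk E'' - v + w)$, while the $\lambda_w$-weights
of $W_l$ are at least $-w (\rk E' + a) = -w (\rk E'' - v)$. By
Proposition~\ref{prop window}, applied locally on $B$, the groups
$\bH^* (W_l)$ are the cohomology groups of $\calF \otimes W_l$ on the
Grassmann bundle. Since $Z$ has the expected codimension, these
sheaves form a Koszul resolution of the sheaf $\calF \otimes W_0$ on
$Z$. Thus the latter has no higher cohomology, and $\bH^0 (W_0)$ maps
onto its sections. The last claim now follows from Lemma~\ref{lemma
covariants} and the acyclicity of $\calF$.
\end{proof}

\section{Varieties of subfunctors} \label{sec subfunctors}

In this section $A$ is any algebra. We fix a set $\calC = \{ X_1,
\ldots, X_n \}$ of pairwise non-isomorphic indecomposable
$A$-modules such that $\add \calC$ contains the images of its
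morphisms.

A \emph{$\calC$-module} is a contravariant linear functor from $\add
\calC$ to finite dimensional vector spaces. Each $A$-module $N$ gives
a $\calC$-module $\wh N := \Hom (-, N)$, and the $\wh X_i$ are the
indecomposable projective ones. Let $\tr N$ be the sum of the images
of all maps $X_i \to N$. If $K$ is a submodule of a module in $\add
\calC$, then $\tr K \in \add \calC$ and $\wh K = \wh{\tr K}$. So the
category of $\calC$-modules has global dimension at most $2$. In
particular, the vectors $\bdim \wh X_i$ form a basis of $\bbZ^n$.

The $\calC$-modules are the representations of a quiver $\Theta$ on
$[1, n]$ bound by an admissible ideal $\mathfrak{a}$. Let
$\mathfrak{m}$ be the arrow ideal, and let $R \subseteq \mathfrak{a}$
be a set of relations lifting a basis of $\mathfrak{a} /
(\mathfrak{m} \mathfrak{a} + \mathfrak{a} \mathfrak{m})$. The arrows
and the elements of $R$ count $\Ext^1$ and $\Ext^2$ between the
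simple objects~\cite{BongartzForms}. Hence the homological Euler form
is
\[
\langle a, b \rangle_\calC = a \cdot b - \sum_\alpha a_{s \alpha}
b_{t \alpha} + \sum_{\rho \in R} a_{s \rho} b_{t \rho}.
\]

We call the numbering of $\calC$ \emph{admissible} if, for each $j$,
we have $\Ext^1 (W, W) = 0$ for all $\calC$-modules $W$ satisfying
\begin{equation} \label{eq W}
\begin{gathered}
\text{$W (X_i) = 0$ for $i < j$, and} \\
\text{the maps $W (\varphi)$, $\varphi : X_j \to X$, have no common
kernel for $X \in \calC$.}
\end{gathered}
\end{equation}
The second line says that no nonzero submodule of $W$ vanishes at
$X_j$. The modules satisfying~\eqref{eq W} are closed under
extensions. Suppose that all nonzero non-isomorphisms from $X_j$ to
members of $\calC$ end in modules $X_i$ with $i < j$. Then these $W$
are semisimple, so the condition holds for this $j$. In particular,
$\calC$ has an admissible numbering if it contains no cycle.

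Let $I$ be an injective $A$-module and $F \subseteq \wh I$ a
subfunctor. A projective cover $\wh{U'} \to F$ is induced by a map
$U' \to I$. If $K$ is its kernel and $U := \tr K$, we obtain a
minimal projective resolution
\begin{equation} \label{eq resolution}
0 \to \wh U \to \wh{U'} \to F \to 0.
\end{equation}
The inclusion $U \to U'$ is a radical map. Since $I$ is injective,
$\Ext^1 (F, \wh I) = 0$, and therefore $\Ext^1 (F, \wh I / F) = 0$.
If $\bdim F = \bdim \wh M$ for some $M \in \add \calC$, then $U'
\simeq U \oplus M$.

Fix $M \in \add \calC$ with $M \subseteq I$. Let $Z$ be the
projective scheme of the subfunctors $F \subseteq \wh I$ with $\bdim
F = \bdim \wh M$, and put $v := \bdim \wh I - \bdim \wh M$. For $X
\in \add \calC$ let $\calV (X)$ be the bundle on $Z$ with fibres $\wh
I (X) / F (X)$. Let $\calV$ be the family of the bundles $\calV
(X_i)$.

\begin{proposition} \label{prop vanishing}
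If $\calC$ has an admissible numbering, then the following hold.
\begin{enumerate}
\item $Z$ is a smooth variety, and $F \simeq \wh M$ on a dense open
subset.
\item $\omega_Z^{-1} \simeq \det \calV (M) \otimes \bigotimes_i (\det
\calV (X_i))^{\langle \be_i, v \rangle_\calC}$.
\item The sheaves $\calO_Z$ and $(\det \calV (M))^{-1}$ are
$\calV$-acyclic.
\item The map $T (\wh I) \to H^0 (Z, T (\calV))$ is surjective for
each good functor $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $f := \bdim \wh M$ and let $m_i$ be the multiplicity of $X_i$ in
$M$. Then $\langle f, w \rangle_\calC = m \cdot w$ for all $w$.

\emph{Step 1: equations.} Take the resolution~\eqref{eq resolution}
of $\wh I$ itself, and let $u$ and $u'$ be the multiplicity vectors
of its terms in degrees $0$ and $1$. Form $\bbY$ and $G$ as in
Section~\ref{sec framed}. The pairs consisting of a $\calC$-module
$V$ with dimension vector $v$ and a morphism $\wh I \to V$ form a
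closed subscheme $\bbM \subseteq \bbY$. Moreover, $\wt Z := \bbM \cap
\bbY^\circ$ is a principal $G$-bundle over $Z$. Evaluating the
relations in $R$ and the relations of $\wh I$, lifted to the path
algebra, we obtain an equivariant map
\[
\mu : \bbY \to E := \bigoplus_{\rho \in R} \Hom (V_{s \rho}, V_{t
\rho}) \oplus \bigoplus_i V_i^{u_i'}.
\]

The set $R$ need not generate $\mathfrak{a}$. However, by Nakayama's
lemma, the zero scheme of $\mu$ agrees with $\bbM$ near $0$. The set
where they differ is closed and invariant, so some $g \in k [\bbY]^G$
with $g (0) = 1$ vanishes on it. The origin lies in the orbit closure
of each point of $\bbM$, so $g = 1$ at all such points. Thus $\bbM$
is the zero scheme of $\mu$ in $\bbY_g$.

We have
\[
\dim \bbY - \dim E - \dim G = (u - u') \cdot v - \langle v, v
\rangle_\calC = \langle f, v \rangle_\calC.
\]
The tangent space $\Hom (F, \wh I / F)$ of $Z$ at $F$ has this same
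dimension, because the higher $\Ext$-groups vanish. So $Z$ is smooth,
and the Koszul complex $\calO \otimes \Lambda^\bullet E^*$ resolves
$\calO_{\wt Z}$ on $\bbY_g^\circ$. By adjunction, $\omega_Z^{-1}$ is
given by the character $\det \bbY \otimes (\det E)^{-1}$. The
exponent of $\det V_i$ in it is
\[
u_i - u_i' - \langle v, \be_i \rangle_\calC + \langle \be_i, v
\rangle_\calC = m_i + \langle \be_i, v \rangle_\calC,
\]
which proves~(2).

\emph{Step 2: vanishing.} Assume that $\bbS_w$ meets $\bbM$. Then $w$
is the dimension vector of a nonzero $\calC$-module
satisfying~\eqref{eq W}. It has no self-extensions, so $\langle w, w
\rangle_\calC > 0$. The $\lambda_w$-weights of $E$ are at most $1$,
and the part of weight $1$ has dimension
\[
\varepsilon (w) := u' \cdot w + \sum_{\rho \in R} (v - w)_{s \rho}
w_{t \rho}.
\]
Therefore
\begin{equation} \label{eq key}
\eta (w) - \varepsilon (w) = (u - u') \cdot w - \langle v - w, w
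\rangle_\calC = m \cdot w + \langle w, w \rangle_\calC > m \cdot w.
\end{equation}
Let $W := T (V) \otimes (\det V (M))^{-c}$, where $T$ is good and $c
\in \{ 0, 1 \}$. The weights of $\Lambda^l E^* \otimes W$ are at
least $-\varepsilon (w) - m \cdot w$, which exceeds $-\eta (w)$
by~\eqref{eq key}. By Proposition~\ref{prop window}, the cohomology
of $W$ on $Z$ equals $H_G^* (\bbY_g, \calO \otimes \Lambda^\bullet
E^* \otimes W)$. On the other hand, Lemma~\ref{lemma Donkin} gives
\[
H^i (G, k [\bbY]_g \otimes \Lambda^l E^* \otimes W) = 0 \qquad
\text{for $i \geq \max \{ l, 1 \}$}.
\]
This proves~(3). As $g = 1$ on $\wt Z$, it also shows that each
section of $T (\calV)$ comes from $(k [\bbY] \otimes T (V))^G$.

\emph{Step 3: sections.} The numbering is no longer needed, so we
renumber $\calC$ by non-decreasing dimension. A \emph{diagram of
level $s$} consists of finitely many morphisms between $X_1$, \ldots,
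$X_s$ and finitely many elements of $\wh I (X_1)$, \ldots, $\wh I
(X_s)$. It determines a space $\bbY'$ of framed representations, with
an action of $G_s := \prod_{i \leq s} \GL (V_i)$, and an equivariant
map $\wt Z \to \bbY'$. Hence, for a good functor $T$, each element
\[
c \in \bigl( k [\bbY'] \otimes T (V_1, \ldots, V_s, \wh I (X_{s +
1}), \ldots, \wh I (X_n)) \bigr)^{G_s}
\]
gives a section of $T (\calV)$. We show by induction on $s$ that this
section comes from $T (\wh I)$. The case $s = 0$ is trivial, and the
case $s = n$ gives~(4).

An endomorphism of $X_s$ is the sum of a scalar and a radical map.
The latter factors through its image, which lies in $\add \{ X_1,
\ldots, X_{s - 1} \}$. After changing the diagram and substituting in
$c$, we may thus assume that there are no loops at $s$. Then
\[
\bbY' = \bbY'' \times \Hom (E_1, V_s) \times \Hom (V_s, E_2).
\]
Here $\bbY''$ does not involve $V_s$, the space $E_2$ is a direct sum
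of spaces $V_i$ with $i < s$, and $E_1$ is the direct sum of such
spaces and a constant space $k^b$. Apply Lemma~\ref{lemma covariants}
to the homogeneous parts of $\Sym (V_s \otimes E_2^*) \otimes T$. The
kernel is good for $G_{s - 1}$, so $c$ lifts to a $G_{s -
1}$-invariant element of
\[
k [\bbY'' \times \Hom (E_1, E_2)] \otimes T (V_1, \ldots, V_{s - 1},
E_1, \wh I (X_{s + 1}), \ldots, \wh I (X_n)).
\]
The space $\bbY'' \times \Hom (E_1, E_2)$ belongs to the diagram of
level $s - 1$ obtained by composing through $X_s$. The marked
elements give a map $k^b \to \wh I (X_s)$. Let $T'$ be the good
functor obtained from $T$ by substituting $E_1$, with $k^b$ replaced
by $V_s$, for the variable $V_s$. The induction hypothesis applies to
$T'$. Since $\wh I \to \calV$ is a morphism of functors, the natural
map $T' (\calV) \to T (\calV)$ is compatible with $T' (\wh I) \to T
(\wh I)$. This completes the induction.

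Finally, (4) for the constant functor shows that $Z$ is connected.
The projective subfunctors form an open subset of $Z$, which contains
$\wh M$, and they are all isomorphic to $\wh M$. This proves~(1).
\end{proof}

\section{Reflections} \label{sec reflections}

Let $\Delta$ be a quiver without oriented cycles. Let $M \subseteq I$
be $k \Delta$-modules with $\Ext^1 (I, I) = 0$. Put $\bd := \bdim M$,
$v := \bdim I - \bd$ and
\begin{equation} \label{eq D}
\calD := \bigotimes_{y \in \Delta_0} (\det \calQ_y)^{\langle \be_y, v
\rangle}.
\end{equation}
We call the pair $(M, I)$ \emph{positive} if $\Sigma (M, I)$ is mild
and satisfies (V1) and (V2) for this $\calD$.

\begin{proposition} \label{prop reflection}
Let $x$ be a sink such that $S_x$ is not a direct summand of $I$. If
$(\sigma M, \sigma I)$ is positive, then so is $(M, I)$.
\end{proposition}

\begin{proof}
We mark by primes the data belonging to $M' := \sigma M \subseteq I'
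:= \sigma I$. In particular, $\Sigma' := \Sigma (M', I')$. Let $a$ be
the multiplicity of $S_x$ in $M$. On $\Sigma'$ consider the natural
map
\[
E' := \calQ'_x \to E'' := \bigoplus_{t \alpha = x} \calQ'_{s \alpha}.
\]
Then $\rk E'' - \rk E' = v_x + a$. Define $Z$ as in
Proposition~\ref{prop Grassmann}, with quotients $\calU$ of rank
$v_x$. The cokernel of $I' (x) \to \bigoplus I (s \alpha)$ is $I
(x)$. Hence $Z$ is the scheme of pairs $(N', N) \in \Sigma' \times
\Gr (I, \bd)$ with $N (y) = N' (y)$ for $y \neq x$. Under the
projection $\pi : Z \to \Gr (I, \bd)$ we have $\calQ_x = \calU$ and
$\calQ_y = \calQ_y'$ for $y \neq x$.

Let $\calH$ be the principal $\GL (\bd') \times \GL (\bd_x)$-bundle
over $Z$ obtained by choosing bases. By Lemma~\ref{lemma transfer},
its points are the following triples:
\begin{itemize}
\item a module $N' \in \ol{\calO (M')}$ such that $N' (x) \to
\bigoplus N' (s \alpha)$ is injective, with cokernel $C$ of dimension
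$\bd_x - a$;
\item a linear map $\theta : C \to k^{\bd_x}$, which together with
$N'$ defines a module $N \in \rep (\bd)$;
\item a monomorphism $N \to I$.
\end{itemize}
As $\Ext^1 (N, I) = 0$ for $N \subseteq I$, the scheme $\calH$ arises
from $\ol{\calO (M')}$ by passing to open subsets and to vector
bundles, of ranks $(\bd_x - a) \bd_x$ and $\langle \bd, \bdim I
\rangle$. So $Z$ is a variety. It is mild, because $\Sigma'$ is mild
and so $\ol{\calO (M')}$ is mild at all modules that embed into $I'$.
Since $\langle \bd', \bdim I' \rangle = \langle \bd, \bdim I \rangle
- a \dim I (x)$, we get
\[
\dim Z = \dim \Sigma' + a \dim I (x) - a \bd_x = \dim \Sigma' + a
v_x.
\]
On the dense open subset where $N' \simeq M'$ and $\theta$ is
injective, we have $N \simeq M$ and $N' = \sigma N$. The assignment
$N \mapsto (\sigma N, N)$ is a morphism on the set of submodules $N
\simeq M$. Thus $\pi$ is birational onto $\Sigma (M, I)$.

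Apply Proposition~\ref{prop Grassmann} with $\calF =
\calO_{\Sigma'}$. It gives (V1) for $Z$, since the map $\bigoplus I
(s \alpha) \to \calU$ factors through $I (x)$. Next, adjunction gives
\[
\omega_Z = \omega_{\Sigma'} \otimes (\det \calU)^{-v_x - a} \otimes
(\det E'')^{v_x} \otimes (\det E')^{-v_x}.
\]
Comparing the Euler forms of the two quivers, we find
\[
\calD = \calD' \otimes (\det \calU)^{v_x} \otimes (\det E'')^{-v_x}
\otimes (\det E')^{v_x + a}.
\]
Hence $\omega_Z \otimes \calD = \omega_{\Sigma'} \otimes \calD'
\otimes (\det E')^a \otimes (\det \calU)^{-a}$. So
Proposition~\ref{prop Grassmann} with $\calF = \omega_{\Sigma'}
\otimes \calD'$ gives (V2) for $Z$. We conclude by
Proposition~\ref{prop descent}.
\end{proof}

\section{Modules with finitely many submodules} \label{sec finite}

Throughout this section $\Delta$ is Euclidean, and $M$ is a module
with only finitely many submodules up to isomorphism. We fix an
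injective module $I$ containing $M$ and put $M_0 := M_\rr \oplus
M_\rqq$.

We first choose $\calC$. Call a tube \emph{chosen} if it is not
homogeneous or contains a summand of $M_\rr$. Let $\ell$ bound the
lengths of the indecomposable summands of $M_\rr$, and let $r$ bound
the ranks of the tubes. Let $\calC_\rr$ consist of the indecomposable
modules of length at most $\ell + r$ in the chosen tubes, and let $E$
be their direct sum. Since $\tau E \simeq E$, the number $\hom (E,
X)$ is bounded for indecomposable preinjective $X$. So there is a
bound $c$ for the dimension of the sum of the images of all maps from
$E$ to such an $X$.

Let $\calC_\rqq$ be a finite set of indecomposable preinjective
modules that is closed under successors and contains the injective
ones and all those of dimension at most $c + \dim M$. Put $\calC :=
\calC_\rr \cup \calC_\rqq$. Then $M_0$, $\tau^- M_0$ and $I$ belong
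to $\add \calC$. Moreover,
\begin{equation} \label{eq trace}
\dim \tr X \leq c < \dim X - \dim M
\end{equation}
for each indecomposable preinjective $X \notin \calC$.

\begin{lemma} \label{lemma order}
The category $\add \calC$ is closed under factor modules, and $\calC$
has an admissible numbering.
\end{lemma}

\begin{proof}
Let $X = \tr X$ be indecomposable. Then $X$ is not preprojective. If
$X$ is preinjective, then $X \in \calC$ by~\eqref{eq trace}. If $X$
is regular, then, being uniserial, it is a factor of a single member
of $\calC_\rr$, so $X \in \calC_\rr$.

List $\calC_\rqq$ first, so that nonzero non-isomorphisms go from
later to earlier modules. Then list the chosen tubes one after
another, each by non-decreasing length. Only the case $X_j \in
\calC_\rr$ needs an argument. Let $W$ satisfy~\eqref{eq W}. A
non-injective map from $X_j$ to a member of $\calC_\rr$ factors
through an earlier module, so $W$ annihilates it. Hence $W$ is
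supported on the chain $X_j = Y_0 \subset Y_1 \subset \cdots \subset
Y_t$ of the members of $\calC_\rr$ that contain $X_j$. A morphism
between two of these modules is a scalar multiple of the inclusion
(if there is one) plus a non-injective map. A non-injective map
remains non-injective on $Y_0$, so by~\eqref{eq W} it acts as zero on
$W$, and the inclusions act injectively. Thus $W$ is a projective
representation of a linearly oriented quiver of type $\mathbb{A}$.
The same description applies to any extension of $W$ by $W$, so such
an extension splits.
\end{proof}

Let $Z$ be the variety of Section~\ref{sec subfunctors} for $\calC$,
$M_0$ and $I$. The next lemma is the only place where we use the
hypothesis on $M$.

\begin{lemma} \label{lemma kernel}
Let $F \in Z$, and let $U \subseteq K \subseteq U'$ be as
in~\eqref{eq resolution}. Then $K = U \oplus K_\rp$ and $\dim K_\rp
\leq \dim M$.
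\end{lemma}

\begin{proof}
We have $U' \simeq U \oplus M_0$, so $\dim K / U \leq \dim M$. The
trace commutes with direct sums. Hence it suffices to exclude an
indecomposable summand $X$ of $K$ that is neither preprojective nor
in $\calC$. By~\eqref{eq trace}, such an $X$ is regular.

The module $N := U'_\rqq / U_\rqq$ is preinjective and belongs to
$\ol{\calO (M_\rqq)}$. If the tube of $X$ is not chosen, then $X
\subseteq U'_\rqq$ and $X \cap U = 0$. So $X$ is a homogeneous
submodule of $N$, contrary to Lemma~\ref{lemma criterion}(2).

Hence $X$ lies in a chosen tube and has length greater than $\ell +
r$. Then $Y := \tr X$ is an indecomposable summand of $U$ of length
$\ell + r$. Modulo the preinjective parts, the inclusion $U \to U'$
induces a radical map
\[
\psi = (z, g) : U_\rr \to U_\rr \oplus M_\rr.
\]
By the snake lemma $\Ker \psi$ embeds into $N$. So some simple object
$S$ of the tube of $X$ is not a composition factor of $\Ker \psi$.
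The endomorphism $z$ is nilpotent and preserves the regular submodule
$K_1 := \bigcap_{s \geq 0} \Ker (g z^s)$. The successive factors of
the filtration of $K_1$ by the kernels of the powers of $z$ embed
into $\Ker \psi$. Thus $S$ does not occur in $K_1$, and $Y \cap K_1$
has length less than $r$. Finally, $Y / (Y \cap K_1)$ embeds into a
power of $M_\rr$, so its length is at most $\ell$. This contradicts
the length of $Y$.
\end{proof}

\begin{proposition} \label{prop far}
If $\Phi^t$ annihilates all preprojective modules of dimension at
most $\dim M$, then $(\Phi^t M, \Phi^t I)$ is positive.
\end{proposition}

\begin{proof}
Note that $\Phi^t M = \Phi^t M_0$. Let $F \mapsto \wt F$ be the right
exact functor from $\calC$-modules to $k \Delta$-modules that sends
$\wh X$ to $\Phi^t X$ for $X \in \add \calC$. Choose a left $\add
\calC$-approximation $P_x^t \to X_x^0$. Its cokernel $X_x^1$ lies in
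$\add \calC$, and the sequence
\[
0 \to \Hom (X_x^1, X) \to \Hom (X_x^0, X) \to (\Phi^t X) (x) \to 0
\]
is exact for $X \in \add \calC$. Consequently, $\wt F (x) = \Coker (F
(X_x^1) \to F (X_x^0))$ for all $F$.

Let $F \in Z$. Then $\wt F = \Phi^t U' / \Phi^t U$ has the dimension
vector of $\Phi^t M$. The kernel of $\wt F \to \Phi^t I$ is $\Phi^t K
/ \Phi^t U$, which is zero by Lemma~\ref{lemma kernel}. By the snake
lemma we obtain a morphism $\pi : Z \to \Gr (\Phi^t I, \bdim \Phi^t
M)$, $F \mapsto \wt F$, and exact sequences of vector bundles
\begin{equation} \label{eq bundles}
0 \to \calV (X_x^1) \to \calV (X_x^0) \to \calQ_x \to 0.
\end{equation}
If $F \simeq \wh M_0$, then $\wt F \simeq \Phi^t M$. Conversely, a
submodule $N \simeq \Phi^t M$ of $\Phi^t I$ gives the subfunctor $X
\mapsto \Hom (\Phi^t X, N)$ of $\wh I$. These are mutually inverse
morphisms between dense open subsets of $Z$ and $\Sigma (\Phi^t M,
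\Phi^t I)$, so $\pi$ is birational onto the latter.

Apply Proposition~\ref{prop Grassmann} to the sequences~\eqref{eq
bundles}, one after another, with $a = 0$. In each case the zero
scheme is $Z$ itself. Together with Proposition~\ref{prop vanishing},
this shows that $Z$ satisfies (V1) and that $(\det \calV (M_0))^{-1}$
is $(\calV, \calQ)$-acyclic.

It remains to compute $\omega_Z \otimes \calD$, with $\calD$ as
in~\eqref{eq D}. Put $v := \bdim \wh I - \bdim \wh M_0$ and $v' :=
\bdim \Phi^t I - \bdim \Phi^t M$. In the split Grothendieck group of
$\add \calC$ consider
\[
b := \sum_i \langle \be_i, v \rangle_\calC [X_i], \qquad b' := \sum_x
\langle \be_x, v' \rangle ([X_x^0] - [X_x^1]).
\]
Extending $\det \calV$ and $\hom$ additively, we have $\omega_Z^{-1}
= \det \calV ([M_0] + b)$ and $\calD = \det \calV (b')$. For $X \in
\calC$,
\begin{align*}
\hom (b, X) & = \langle \bdim \wh X, v \rangle_\calC = \hom (X, I) -
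\hom (X, M_0), \\
\hom (b', X) & = \langle \bdim \Phi^t X, v' \rangle = \hom (b, X) +
\dim_k \Ext^1 (X, M_0).
\end{align*}
The last term equals $\hom (\tau^- M_0, X)$ by the Auslander--Reiten
formula. As the matrix $(\hom (X_i, X_j))$ is invertible, $b' = b +
[\tau^- M_0]$. Thus
\[
\omega_Z \otimes \calD = (\det \calV (M_0))^{-1} \otimes \det \calV
(\tau^- M_0),
\]
and (V2) follows. Now we use Proposition~\ref{prop descent}.
\end{proof}

\section{Modules with infinitely many submodules and factor modules}
\label{sec infinite}

We turn to the other alternative. The argument shows that the
behaviour of Zwara's example~\cite{ZwaraBad} occurs whenever
condition~(3) of Theorem~\ref{thm Euclid} fails.

\begin{proposition} \label{prop bad}
Let $M$ be a module over a Euclidean quiver. If $M$ has infinitely
many non-isomorphic submodules and infinitely many non-isomorphic
factor modules, then $\ol{\calO (M)}$ does not satisfy Serre's
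condition $(S_2)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma criterion}(1) and its dual, infinitely many
simple homogeneous modules are both submodules of $M_\rqq$ and factor
modules of $M_\rp$. There are only finitely many possibilities for
the preinjective cokernels and the preprojective kernels. So we find
two non-isomorphic such modules $R$ and $R'$, whose tubes contain no
summand of $M_\rr$, with the same cokernel $N_\rqq$ and the same
kernel $N_\rp$. Put $M_0 := M_\rr \oplus M_\rqq$ and
\[
N := N_\rp \oplus R \oplus R' \oplus M_\rr \oplus N_\rqq \in
\ol{\calO (M)}.
\]
Note that $\partial N_\rqq = \partial M_0$.

Let $\calX$ be the variety of pairs $(L, L_1)$, where $L \in \rep
(\bdim M)$ and $L_1 \subseteq L$ is a submodule with $L_1 \in
\ol{\calO (M_0)}$ and $L / L_1 \in \ol{\calO (M_\rp)}$. It is a fibre
bundle over a product of Grassmannians, whose fibre is the product of
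these two orbit closures and an affine space. Since $\Ext^1 (M_\rp,
M_0) = 0$, the projection is a projective surjection $\pi : \calX \to
\ol{\calO (M)}$. By Lemma~\ref{lemma defect} the fibre over $M$ is a
point, so $\dim \calX = \dim \calO (M)$.

Let $\calY$ be the closed set of the triples $(L, L_1, L_1')$ in
$\calX \times_{\ol{\calO (M)}} \calX$ such that either $L_1 = L_1'$,
or there is a submodule $L_2 \subseteq L_1 \cap L_1'$ with $L_1 /
L_2$ and $L_1' / L_2$ in $\ol{\calO (M_\rr)}$. We make two
observations about $\calY$.

First, let $\Omega$ be the open neighbourhood of $N$ where $\partial
L_\rqq \leq \partial M_0$. Over $\Omega$, each $L_1$ contains
$L_\rqq$ with a regular quotient, by Lemma~\ref{lemma defect}. The
pairs with $L_1 \not\simeq M_0$ and $L / L_1 \not\simeq M_\rp$ form a
closed subset of $\calX$ of codimension at least $2$. Let $\Omega'$
be the complement of its image in $\Omega$. Then all triples over
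$\Omega'$ belong to $\calY$. Indeed, if $L / L_1$ or $L / L_1'$ is
preprojective, then $L_1 = L_1'$, since neither submodule has a
preprojective summand. Otherwise $L_1 \simeq M_0 \simeq L_1'$, and we
take $L_2 := L_\rqq$.

Secondly, each point of $\pi^{-1} (N)$ is the direct sum of $N_\rqq$
and a regular submodule of $R \oplus R' \oplus M_\rr$. So it either
contains $R$ or lies in the complement of $R$. These two conditions
divide $\pi^{-1} (N)$ into two disjoint closed parts. They contain $R
\oplus M_\rr \oplus N_\rqq$ and $R' \oplus M_\rr \oplus N_\rqq$,
respectively. If $(N, L_1, L_1') \in \calY$, then $L_1$ and $L_1'$
lie in the same part. To see this, note that $L_2$ is also the direct
sum of $N_\rqq$ and a regular module, by Lemma~\ref{lemma defect}.
The regular modules are the semistable modules for the weight given
by the defect. So, by~\cite{King}, the regular module $L_1 / L_2 \in
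\ol{\calO (M_\rr)}$ has the same composition factors as $M_\rr$.
Hence $R \subseteq L_1$ if and only if $R \subseteq L_2$, and
likewise for $L_1'$.

Suppose that $\ol{\calO (M)}$ satisfies $(S_2)$. Let $\Xi$ be the
spectrum of the henselization of its local ring at $N$, and $\Xi'
\subseteq \Xi$ the preimage of $\Omega'$. The complement of $\Xi'$
has codimension at least $2$, so $\Xi'$ is connected by Hartshorne's
theorem~\cite{Hartshorne}. As $\pi$ is proper, the division of
$\pi^{-1} (N)$ extends to a division of the base change $\calX_\Xi$
into two open and closed parts $\calX_1$ and $\calX_2$. Their images
are closed and cover $\Xi$. Both parts are flat over $\calX$, so both
images meet $\Xi'$. Hence the images have a common point in $\Xi'$.
By the first observation, $\calX_1 \times_\Xi \calX_2$ meets
$\calY_\Xi$. The intersection is proper over $\Xi$, so it has a point
over $N$. This contradicts the second observation.
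\end{proof}

\section{Proofs of the main results} \label{sec proofs}

In this section $I$ is an injective module into which all modules
with dimension vector $\bd := \bdim M$ embed.

\begin{proof}[Proof of Theorem~\ref{thm Euclid}]
Normal varieties and Cohen--Macaulay varieties satisfy $(S_2)$. So
each of (1) and (2) implies (3), by Proposition~\ref{prop bad}.

Assume (3). Passing to the opposite quiver if necessary, we may
assume that $M$ has only finitely many submodules up to isomorphism.
By Proposition~\ref{prop far}, the pair $(\Phi^t M, \Phi^t I)$ is
positive for $t \gg 0$. The successive reflections of $I$ are
preinjective and have no self-extensions. In particular, they have no
simple projective summands. Applying Proposition~\ref{prop
reflection} repeatedly, we find that $(M, I)$ is positive. By
Lemma~\ref{lemma transfer}, $\ol{\calO (M)}$ is mild.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor Euclid}]
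Part~(1) follows from Theorem~\ref{thm Euclid}, Lemma~\ref{lemma
criterion}(1) and duality. For the Kronecker quiver, the only proper
nonzero quotient of a simple regular module is the simple injective
module. So a simple regular module embeds into each non-simple
indecomposable preinjective module, but into no semisimple module.
This and the dual statement give~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm Dynkin}]
Dividing the algebra by the annihilator of $M$ does not change
$\ol{\calO (M)}$, so we may assume that $M$ is faithful. Let $\calC$
consist of the indecomposable modules that embed into powers of $M$.
Then $\add \calC$ is closed under submodules and contains the
projective modules. As $\calC$ contains no cycle, it has an
admissible numbering.

Let $Z$ be as in Proposition~\ref{prop vanishing}. Define $\pi : Z
\to \Gr (I, \bd)$ by $\pi (F) (x) := F (P_x)$, so that $\calQ_x =
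\calV (P_x)$. The morphism $\pi$ is birational onto $\Sigma (M, I)$,
with the inverse $N \mapsto \wh N$ on the set of submodules $N \simeq
M$. Condition (V1) holds by Proposition~\ref{prop vanishing}.

Assume that $X_i$ is not projective. The minimal projective
resolution of the simple $\calC$-module at $X_i$ is then induced by
an exact sequence $0 \to U \to U' \to X_i \to 0$ in $\add \calC$. So
for each module $N$,
\[
\langle \be_i, \bdim \wh N \rangle_\calC = \hom (X_i, N) - \hom (U',
N) + \hom (U, N) \geq 0,
\]
with equality for $N = I$. Hence $\langle \be_i, v \rangle_\calC \leq
0$. Let $\calD$ be the product of the bundles $(\det \calV
(X_i))^{\langle \be_i, v \rangle_\calC}$ over the projective modules
$X_i$. It is a pull-back from $\Gr (I, \bd)$. By
Proposition~\ref{prop vanishing}(2), $\omega_Z \otimes \calD$ is the
product of $(\det \calV (M))^{-1}$ and non-negative powers of the
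bundles $\det \calV (X_i)$. Thus (V2) follows from
Proposition~\ref{prop vanishing}(3). By Proposition~\ref{prop
descent} and Lemma~\ref{lemma transfer}, $\ol{\calO (M)}$ is mild.

Finally, a Dynkin quiver has only finitely many indecomposable
representations, and they form no cycle~\cite{ASS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} S.~Abeasis, A.~Del Fra and H.~Kraft, \emph{The geometry
of representations of $A_m$}, Math. Ann. \textbf{256} (1981),
401--418.

\bibitem{ABW} K.~Akin, D.~A.~Buchsbaum and J.~Weyman, \emph{Schur
functors and Schur complexes}, Adv. Math. \textbf{44} (1982),
207--278.

\bibitem{ASS} I.~Assem, D.~Simson and A.~Skowro\'nski, \emph{Elements
of the Representation Theory of Associative Algebras. Vol.~1},
Cambridge Univ. Press, 2006.

\bibitem{BGP} I.~N.~Bernstein, I.~M.~Gelfand and V.~A.~Ponomarev,
\emph{Coxeter functors and Gabriel's theorem}, Russian Math. Surveys
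\textbf{28} (1973), no.~2, 17--32.

\bibitem{Bobinski} G.~Bobi\'nski, \emph{Normality of maximal orbit
closures for Euclidean quivers}, arXiv:1109.2390.

\bibitem{BZ1} G.~Bobi\'nski and G.~Zwara, \emph{Normality of orbit
closures for Dynkin quivers of type $\mathbb{A}_n$}, Manuscripta
Math. \textbf{105} (2001), 103--109.

\bibitem{BZ2} G.~Bobi\'nski and G.~Zwara, \emph{Schubert varieties
and representations of Dynkin quivers}, Colloq. Math. \textbf{94}
(2002), 285--309.

\bibitem{BongartzForms} K.~Bongartz, \emph{Algebras and quadratic
forms}, J. London Math. Soc. (2) \textbf{28} (1983), 461--469.

\bibitem{BongartzMorita} K.~Bongartz, \emph{A geometric version of
the Morita equivalence}, J. Algebra \textbf{139} (1991), 159--171.

\bibitem{Chindris} C.~Chindris, \emph{On the geometry of orbit
closures for representation-infinite algebras}, arXiv:1108.5996.

\bibitem{CBS} W.~Crawley-Boevey and J.~Sauter, \emph{On quiver
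Grassmannians and orbit closures for representation-finite algebras},
Math. Z. \textbf{285} (2017), 367--395.

\bibitem{Donkin} S.~Donkin, \emph{The normality of closures of
conjugacy classes of matrices}, Invent. Math. \textbf{101} (1990),
717--736.

\bibitem{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT
quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem{Hartshorne} R.~Hartshorne, \emph{Complete intersections and
connectedness}, Amer. J. Math. \textbf{84} (1962), 497--508.

\bibitem{Jantzen} J.~C.~Jantzen, \emph{Representations of Algebraic
Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{King} A.~D.~King, \emph{Moduli of representations of
finite-dimensional algebras}, Quart. J. Math. Oxford Ser. (2)
\textbf{45} (1994), 515--530.

\bibitem{KP} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy
classes of matrices are normal}, Invent. Math. \textbf{53} (1979),
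227--247.

\bibitem{LW} A.~C.~L\H{o}rincz and J.~Weyman, \emph{Free resolutions
of orbit closures of Dynkin quivers}, arXiv:1801.00193.

\bibitem{Mathieu} O.~Mathieu, \emph{Filtrations of $G$-modules}, Ann.
Sci. \'Ecole Norm. Sup. (4) \textbf{23} (1990), 625--644.

\bibitem{PS} M.~Pressland and J.~Sauter, \emph{On quiver
Grassmannians and orbit closures for gen-finite modules}, Algebr.
Represent. Theory \textbf{25} (2022), 413--445.

\bibitem{Riedtmann} Ch.~Riedtmann, \emph{Degenerations for
representations of quivers with relations}, Ann. Sci. \'Ecole Norm.
Sup. (4) \textbf{19} (1986), 275--301.

\bibitem{Ringel} C.~M.~Ringel, \emph{Tame Algebras and Integral
Quadratic Forms}, Lecture Notes in Math. 1099, Springer, 1984.

\bibitem{Sutar} K.~Sutar, \emph{Orbit closures of representations of
source-sink Dynkin quivers}, arXiv:1112.0769.

\bibitem{Teleman} C.~Teleman, \emph{The quantization conjecture
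revisited}, Ann. of Math. (2) \textbf{152} (2000), 1--43.

\bibitem{ZwaraUni} G.~Zwara, \emph{Unibranch orbit closures in module
varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002),
877--895.

\bibitem{ZwaraBad} G.~Zwara, \emph{An orbit closure for a
representation of the Kronecker quiver with bad singularities},
Colloq. Math. \textbf{97} (2003), 81--86.

\bibitem{ZwaraDynkin} G.~Zwara, \emph{Orbit closures for
representations of Dynkin quivers are regular in codimension two}, J.
Math. Soc. Japan \textbf{57} (2005), 859--880.

\bibitem{ZwaraEuclid} G.~Zwara, \emph{Codimension two singularities
for representations of extended Dynkin quivers}, Manuscripta Math.
\textbf{123} (2007), 237--249.

\bibitem{ZwaraSurvey} G.~Zwara, \emph{Singularities of orbit closures
in module varieties}, in: Representations of Algebras and Related
Topics, EMS Ser. Congr. Rep., Eur. Math. Soc., 2011.

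\end{thebibliography}

\end{document}
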